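# The Ramsey property does not require an inaccessible cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if ZFC is consistent, then so is ZF + DC + "every set of reals is Ramsey". This answers Mathias' question of whether his inaccessible cardinal can be removed. We also show that, contrary to a conjecture of Notaro, Baire's grand theorem for all separable metrizable spaces does require an inaccessible.

## 1. Introduction

Let GBT be the statement that a function between separable metrizable spaces is of Baire class 1 exactly when its restriction to every nonempty compact set has a point of continuity. Notaro [No] showed that GBT holds in Solovay's model [So], and conjectured that GBT + DC is consistent relative to ZF.

This is an instance of a general question: which regularity properties of Solovay's model need the inaccessible? Shelah [Sh] proved that Lebesgue measurability does and that the Baire property does not. The best-known remaining case is the Ramsey property. A set $A\subseteq[\omega]^\omega$ is *Ramsey* if, for some infinite $x$, the set $[x]^\omega$ is contained in $A$ or disjoint from it.

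Mathias [Ma] proved that all sets are Ramsey in Solovay's model and asked whether the inaccessible is necessary. The problem is recorded as open in [DK] and [GSW]. To my knowledge, the best result from ZFC alone was a model in which all $\mathbf\Delta^1_3$ sets are Ramsey [JS2]. The inaccessible had also been removed from one consequence of the Ramsey property, the nonexistence of mad families [HS, HLZ].

**Theorem A.** *If ZFC is consistent, then so is ZF + DC + "every subset of $[\omega]^\omega$ is Ramsey" + $\omega_1=\omega_1^L$.*

**Corollary.** *If ZFC is consistent, then so is ZFC + "every set of reals definable from reals and ordinals, and in particular every projective set, is Ramsey and Laver measurable".*

The clause on Laver measurability answers a question of Brendle and Löwe [BL]. Notaro's conjecture goes the other way.

**Theorem B.** *ZF + DC + GBT implies that $\omega_1$ is inaccessible in $L$. Hence this theory is equiconsistent with an inaccessible cardinal.*

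As in [Sh], amalgamation takes the place of the inaccessible in Theorem A. Here we amalgamate ultrafilters, a theme that goes back to Blass [Bl]. We generate a class $\mathcal N$ of ultrafilters from selective ones, in the ground model and in forcing extensions (§§2–5). We prove that cofinally many of its members are amalgamation bases (§§6–7). The reals of our model come from a generic chain of extensions by Laver forcings built from $\mathcal N$ (§8). Theorem B is proved in §9, independently of the rest.

## 2. Trees of ultrafilters

In §§2–7 the ground model is $V=L$. Ultrafilters live on countable sets of $V$, unless they are said to be on a Boolean algebra. Each countable set has a fixed injection $\#$ into $\omega$.

"For $W$-most" and "mod $W$" mean "on a member of $W$", and we freely restrict an ultrafilter to one of its members. "Almost all" means all but finitely many. We write $f(W)$ for the image of $W$ under $f$, and
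$$\lim_{t\to X}W_t=\{A: A\in W_t\text{ for $X$-most }t\}.$$
This limit is a *sum* if the $W_t$ contain pairwise disjoint sets. A nonprincipal ultrafilter is *selective* if every function is constant or injective modulo it.

A *system* is a countable rooted tree $T$ of height $\omega$ with a nonprincipal ultrafilter $D_s$, the *step* at $s$, on the immediate successors of each node $s$. A *condition with stem $s$* is a set $O$ of nodes $\ge s$ which contains $s$, is closed downwards as far as $s$, and contains $D_t$-most successors of each $t\in O$. A condition is itself a system.

The conditions form a σ-centred forcing, with Boolean completion $B_T$. It adds a branch $g$, viewed as a set of nodes, and $g(l)$ denotes its node of height $l$. A branch *passes through* $O$ if it contains the stem and then stays in $O$. An ultrafilter on $T$ *converges to $s$* if it contains every condition with stem $s$.

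A set of nodes is *thin* if its downward closure has no infinite branch; this is absolute. An ultrafilter is thin if it has a thin member. A *front* of $O$ is an antichain in $O$ that meets every branch through $O$. It is thin. Summing the steps along the well-founded tree below it gives its *front ultrafilter*.

We use the following standard facts (cf. [JS1], [GKSW]).

* **(F1)** Given a condition $O_t$ with stem $t$ for each $t$, there is a condition $O$ with any given stem whose part above each $t\in O$ is contained in $O_t$.
* **(F2)** For every $s$ and every dense open set of conditions, some condition $O$ with stem $s$ has a front such that the part of $O$ above each node of the front lies in that set. Every statement is decided by a condition with stem $s$. So the conditions with stem $s$ generate an ultrafilter $G_s$ on $B_T$.
* **(F3)** A branch $g$ is generic iff, for every family $A_s\in D_s$ in $V$, we have $g(l+1)\in A_{g(l)}$ for almost all $l$. In that case, for every family $b_s\in G_s$ in $V$, the generic filter contains $b_s$ for almost all $s\in g$.

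For (F1), each node has only finitely many predecessors. For (F2), give rank $0$ to the stems of members of the dense set, and rank $\le\alpha$ to a node most of whose successors have rank $<\alpha$. An unranked node would be the stem of a condition with no extension in the dense set. Now induct on rank. Fact (F3) follows from (F1) and (F2).

A statement *holds at $s$* if its Boolean value lies in $G_s$. After restricting to a condition with stem $s$, we may then assume it is forced. For a name $\dot U$ for an ultrafilter on a set $\Omega\in V$, put
$$G_s*\dot U=\{A\subseteq\Omega: \text{“}A\in\dot U\text{” holds at }s\}.$$
For a name $\dot n$ for an element of $\Omega$, define $G_s*\dot n$ using the principal ultrafilter at $\dot n$. By (F2), it is an image of a front ultrafilter.

A family of ultrafilters $(y_s)_{s\in T}$ is *continuous* if $y_s=\lim_{t\to D_s}y_t$ for all $s$. Each member of $y_s$ then belongs to $y_t$ for all $t$ in some condition with stem $s$. Hence $y_s=\lim_{t\to X}y_t$ whenever $X$ converges to $s$. The families $(G_s)$ and $(G_s*\dot U)$ are continuous.

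**Lemma 2.1.** *Let $\dot U$ name a selective ultrafilter on $\Omega$. Let $\dot p$ name a map from a member of $\dot U$ into $\dot g$ that is nonconstant mod $\dot U$. Put $X=G_s*\dot p(\dot U)$. There are ultrafilters $W_u=G_u*\dot n_u$ $(u\in T)$ such that, for all $\Gamma\subseteq T\times\Omega$, the following are equivalent:*

* *for $X$-most $u$, for $W_u$-most $n$, $(u,n)\in\Gamma$;*
* *"$(\dot p(n),n)\in\Gamma$ for $\dot U$-most $n$" holds at $s$.*

*In particular, $G_s*\dot U=\lim_{u\to X}W_u$.*

*Proof.* Take a name for a member of $\dot U$ on which $\dot p$ is injective. Let $\dot n_u$ name the preimage of $u$ in it, when there is one. Let $\Gamma'$ be the set of $u$ such that $(u,\dot n_u)\in\Gamma$ holds at $u$. By (F3), for almost all $u\in g$ we have $u\in\Gamma'$ iff $(u,n_u)\in\Gamma$. So $\Gamma'\in p(U)$ iff $(p(n),n)\in\Gamma$ for $U$-most $n$. ∎

A *cover* is a finite-to-one map of systems $\pi:S\to T$ that preserves immediate successors and satisfies $\pi(D_r)=D_{\pi r}$. The root may go to any node. If $h$ is $S$-generic, the branch $\pi h$ through its image is $T$-generic by (F3). A statement about $\pi h$ holds at $r$ iff it holds at $\pi r$.

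An extension of models is *bounding* if every function $\omega\to\omega$ in the larger model is bounded by one in the smaller.

**Lemma 2.2.** *Let $\pi:S\to T$ be a cover, $r\in S$, and $\dot f$ an $S$-name for a function $\omega\to\omega$. There is a $T$-name $\dot f'$ such that $\dot f\le\dot f'[\pi\dot h]$ holds at $r$. Thus $V[\pi h]\subseteq V[h]$ is bounding.*

*Proof.* By (F1) and (F2), some condition with stem $r$ has, for each $j$, a front deciding $\dot f(j)$. The part of this condition lying over $\pi h$ is finitely branching. By König's lemma it meets each of these fronts in a finite set. ∎

## 3. The class $\mathcal N$

Let $\mathcal N^+_0$ consist of the principal and the selective ultrafilters. For $\rho>0$ define $\mathcal N^+_\rho$ as follows.

* If $\operatorname{cf}\rho\le\omega$, it consists of all $\lim_{t\to X}W_t$ with $X,W_t\in\mathcal N^+_{<\rho}$.
* If $\operatorname{cf}\rho>\omega$, it consists of $\mathcal N^+_{<\rho}$ and all $G_s*\dot U$, where the system has its steps in $\mathcal N^+_{<\rho}$ and $\dot U$ names a selective ultrafilter.

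Let $\mathcal N^+$ be the union. For any class $\mathcal K$, a *$\mathcal K$-system* is a system with steps in $\mathcal K$.

Call a selective ultrafilter $U$ of $V[g]$ *robust* if it generates an ultrafilter in every bounding extension $V[h]\supseteq V[g]$ such that $h$ is generic over $V$ for an $\mathcal N^+$-system. Here $h$ ranges over generic extensions of $V[g]$.

The generated ultrafilter is again selective. It is a P-point because, by the ccc, countable subsets of $U$ are covered by countable sets of $V[g]$. It is a Q-point because the extension is bounding. It is therefore again robust. Nonprincipal images of $U$ are isomorphic to $U$, so they too are robust.

Define $\mathcal N_\rho$ and $\mathcal N$ by the same recursion, but allowing only names for robust ultrafilters. Then $\mathcal N\subseteq\mathcal N^+$.

In this section $\mathcal C$ is either hierarchy. The *rank* of $W$ is the least $\rho$ with $W\in\mathcal C_\rho$. If $\operatorname{cf}\rho>\omega$, then $\mathcal C_{<\rho}$ is closed under limits, so it contains all front ultrafilters of $\mathcal C_{<\rho}$-systems. By induction and (F2), each $\mathcal C_\rho$ is closed under images.

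**Lemma 3.1.** *Let $W\in\mathcal C_\rho$ with $\rho>0$, and let $a$ be a function on its underlying set. Then $W=\lim_{t\to X}W_t$, where $X\in\mathcal C_\rho$ and one of the following holds.*

* **(α)** *$X\in\mathcal C_{<\rho}$, the function $a$ is constant mod each $W_t$, and $\lim_{t\to Y}W_t\in\mathcal C_\rho$ for all $Y\in\mathcal C_{<\rho}$.*
* **(β)** *Each $W_t$ lies in $\mathcal C_{<\rho}$, and $a$ is nonconstant mod each $W_t$.*

*If $W=G_s*\dot U$ as in the definition of $\mathcal C_\rho$, and $a$ is nonconstant mod $\dot U$ at $s$, then (β) holds with $X$ as in Lemma 2.1.*

*Proof.* If $W$ is a limit formed from members of $\mathcal C_{<\rho}$, use that representation. So let $W=G_s*\dot U$.

Suppose that $a$ is constant mod $\dot U$ at $s$. Let $X$ be the ultrafilter of a front deciding its value, and put $W_u=G_u*\dot U$. For nonprincipal $Y$ on this front, form a system with first step $Y$, followed by the cones above the nodes of the front. It witnesses that $\lim_YW_u\in\mathcal C_\rho$.

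Otherwise let $p(n)$ be the last $g(l)$ with $\#g(l+1)\le\#a(n)$, and apply Lemma 2.1. If $a$ had a constant value $c(u)$ mod $W_u$ for most $u$, then at $s$ we would have $\#g(l+1)\le\#c(g(l))$ for infinitely many $l$. This contradicts (F3), so (β) holds. ∎

**Lemma 3.2 (conditioning on $a$).** *Let $W\in\mathcal C_\rho$, and let $a$ be a function on its underlying set. Then $W$ is a sum $\lim_{t\to X}W_t$ with $X,W_t\in\mathcal C_\rho$, where $a$ has a constant value $a(t)$ mod $W_t$ and $t\mapsto a(t)$ is finite-to-one. If $W$ is a limit of ultrafilters as in (β), then the $W_t$ can be taken in $\mathcal C_{<\rho}$.*

*Proof.* It suffices to find a set $J\subseteq\mathcal C_\rho$ with $W$ in its Stone–Čech closure, such that $a$ is constant mod each member of $J$ and each value occurs finitely often. The members of $J$ then contain pairwise disjoint sets. So $W$ is their sum along an image $X$ of $W$.

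We induct on $\rho$. For $\rho=0$, take $J=\{W\}$ if $a$ is constant, and principal ultrafilters if $a$ is injective. For $\rho>0$, apply Lemma 3.1.

In case (α), take such a set $J'$ for $X$ and the function $t\mapsto a(t)$. Put $J=\{\lim_YW_t:Y\in J'\}$.

In case (β), take such a set $J_t\subseteq\mathcal C_{<\rho}$ for each $W_t$. Discard its finitely many members on which $\#a<\#t$, and put $J=\bigcup_tJ_t$. ∎

## 4. Points

Let $\mathcal K$ be $\mathcal N^+$, $\mathcal N$, or $\mathcal N_{<\rho}$ with $\operatorname{cf}\rho>\omega$, and let $T$ be a $\mathcal K$-system. A *point* of $T$ is an ultrafilter on $B_T$ of the form $y=\lim_{u\to Y}G_u$, where $Y\in\mathcal K$ lives on a thin antichain. An ultrafilter on $B_T$ *decides* a name $\dot a$ if it contains $[\![\dot a=a]\!]$ for some $a$.

A point can be *conditioned* on any name $\dot a$ for an element of a countable set: extend the antichain by fronts deciding $\dot a$, and apply Lemma 3.2. This gives $y=\lim_{t\to X}y_t$ with $X\in\mathcal K$. The $y_t$ are points containing pairwise disjoint elements of $B_T$. Each $y_t$ decides $\dot a=a(t)$, and $t\mapsto a(t)$ is finite-to-one.

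**Lemma 4.1.** *Let $(y_r)_{r\in S}$ be a continuous family of ultrafilters on $B_T$, and let $h$ be $S$-generic. Then*
$$y_h=\{b:b\in y_r\text{ for almost all }r\in h\}$$
*is an ultrafilter, and $b\in y_r$ iff "$b\in y_{\dot h}$" holds at $r$. For each family $b_r\in y_r$ in $V$, we have $b_r\in y_h$ for almost all $r\in h$. If the $y_r$ are points and $y_h$ decides every $\dot g(l)$, then $y_h$ is generic.*

*Proof.* Everything but the last assertion follows from continuity and (F3).

Fix a dense open set of conditions. For each $r$, (F2) gives a thin antichain $\Phi_r$, and members $O_u$ of the dense set with stems $u\in\Phi_r$, such that $\bigvee_uO_u\in y_r$. One of these joins lies in $y_h$. The branch decided by $y_h$ leaves the downward closure of that $\Phi_r$, so it must contain some $u\in\Phi_r$. Then $O_u\in y_h$. ∎

Now let $\dot z$ be a $T$-name for a branch of another system $Z$. A point *lies over* $s\in Z$ if it contains $[\![\dot z\text{ passes through }O]\!]$ for every condition $O$ with stem $s$.

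**Lemma 4.2.** *Let $y$ lie over $s$. Condition $y$ on a name $\dot a$ for a node of $\dot z$ of greater height than $s$. Then $a(X)$ converges to $s$, and most $y_t$ lie over $a(t)$.*

*Proof.* The first assertion is immediate. For each node $b$, only finitely many $t$ have $a(t)=b$. So a single condition $O_b$ with stem $b$ witnesses the failure for all those $y_t$ that do not lie over $b$. Take $O$ with stem $s$ as in (F1). Most $y_t$ say that $\dot z$ passes through $O$, and hence through $O_{a(t)}$. Those $y_t$ lie over $a(t)$. ∎

If $\dot a$ is the node of height $\operatorname{ht}(s)+1+\#\dot g(l)$, then each $y_t$ also decides $\dot g(l)$.

Iterating Lemma 4.2 produces an *unfolding* of $y$. This consists of:

* a $\mathcal K$-system $S$;
* a strictly increasing finite-to-one map $\tau:S\to Z$, such that $\tau(D_r)$ converges to $\tau r$;
* a continuous family of points $y_r$ over $\tau r$, with $y$ at the root.

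In the *slow* unfolding we always condition on the next node of $\dot z$, so that $\tau$ is a cover. In the *fast* unfolding, the points at height $l+1$ decide $\dot g(l)$.

Suppose $h$ is generic for an unfolding and $y_h$ decides every $\dot g(l)$, as it always does for the fast unfolding. By Lemma 4.1, $y_h$ is the generic filter of a branch $g$, and
$$\dot z[g]=\tau h,\qquad V[g]=V[h].\tag{1}$$
To see that $h\in V[g]$, choose elements $b_r\in y_r$ that are disjoint for siblings. Then $b_r\in y_h$ for almost all $r\in h$, so $h$ can be recovered from $y_h$ and one of its nodes.

**Lemma 4.3.** *If $\dot z$ is forced to be $Z$-generic, then it is forced that almost every node of $\dot z$ has a point over it.*

*Proof.* Let $I$ be the set of nodes with a point over them. By slow unfolding, each $s\in I$ is the stem of a condition inside $I$. By (F3), it suffices to show that $z\cap I$ is infinite.

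For $u\in T$, condition $G_u$ on $\dot a_u=\dot z(\#u)$, obtaining points $y_{u,t}$ with values $a(u,t)$. Each value $b$ occurs finitely often, so we can choose witnesses $O_b$ as in Lemma 4.2.

The generic branch $z$ passes through $O_b$ for almost all $b\in z$. By (F3), "$\dot z$ passes through $O_{\dot a_u}$" therefore holds at $u$ for almost all $u\in g$. For such $u$, most $y_{u,t}$ lie over $a(u,t)$, so "$\dot a_u\in I$" holds at $u$. By (F3) again, $a_u\in I$ for almost all $u\in g$. ∎

## 5. Robust ultrafilters exist

**Proposition 5.1.** *Every $\mathcal N$-system $T$ has a name for a robust ultrafilter.*

*Proof.* **Step 1.** We use $\diamondsuit$ to build a name $\dot U$ for a selective ultrafilter on $\omega$ with the following property.

> (★) Let $\Sigma_s$ $(s\in T)$ be sets of names for integers. Suppose that for each $s$ and each name $\dot X$ for a member of $\dot U$, some element of $\Sigma_s$ is forced into $\dot X$. Then there are $\dot n_s\in\Sigma_s$ such that $\{\dot n_s:s\in\dot g\}\in\dot U$ is forced.

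By CH and the ccc, the nice names for integers and for reals can be listed in type $\omega_1$. We construct names $\dot X_\alpha$ $(\alpha<\omega_1)$ for a $\subseteq^*$-decreasing sequence of infinite sets, which will generate $\dot U$. Choose $\dot X_{\alpha+1}$ so that the $\alpha$-th function $\omega\to\omega$ is constant or injective on it.

For limit $\delta\le\omega_1$, call a map $c$ on $T\times[\delta]^{<\omega}$ *suitable* if each $c(s,E)$ is a nice name forced into $\bigcap_{\alpha\in E}\dot X_\alpha\setminus\#s$. At a countable limit $\delta$, let $c$ be the map guessed by $\diamondsuit$ if it is suitable, and any suitable map otherwise. Take finite sets $E_k$ increasing to $\delta$, and put
$$\dot X_\delta=\{c(s,E_{\#s}):s\in\dot g\}.$$
This is forced to be an infinite pseudo-intersection of the earlier sets.

Given $(\Sigma_s)$ as in (★), there is a suitable $c$ on $T\times[\omega_1]^{<\omega}$ with $c(s,E)\in\Sigma_s$. Its restriction is guessed at some limit stage, which proves (★).

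**Step 2.** *If $\pi:S\to T$ is a cover and $h$ is $S$-generic, then $\dot U[\pi h]$ generates an ultrafilter in $V[h]$.*

Let $\dot A$ be an $S$-name for a subset of $\omega$. For a $T$-name $\dot n$ for an integer, define $v_{\dot n}:S\to2$ by $v_{\dot n}(r)=1$ iff "$\dot n\in\dot A$" holds at $r$. For a name $\dot X$ for a member of $\dot U$, put
$$\Lambda_s(\dot X)=\{v_{\dot n}{\restriction}\pi^{-1}(s):\ \Vdash\dot n\in\dot X\}.$$
These sets are finite and nonempty, and they decrease with $\dot X$. So there is a least one, $\Lambda_s=\Lambda_s(\dot X^s)$.

Working up from the root, we define $v:S\to2$ so that $v{\restriction}\pi^{-1}(s)\in\Lambda_s$ for all $s$. Suppose $v$ is defined over $s$. Let $\dot X$ name $\dot X^{s'}$, where $s'$ is the node of the $T$-generic branch at height $\operatorname{ht}(s)+1$. Choose $\dot n$ forced into $\dot X$ with $v_{\dot n}=v$ over $s$. Over each immediate successor $s'$ of $s$, put $v=v_{\dot n}$. This restriction lies in $\Lambda_{s'}$, because $\dot n\in\dot X^{s'}$ whenever the branch contains $s'$.

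By construction, $v(r')=v(r)$ for $D_r$-most $r'$. So $v$ is eventually constant on $h$.

Apply (★) to $\Sigma_s=\{\dot n:v_{\dot n}=v\text{ over }s\}$. By (F3), for almost all $r\in h$ we have $n_{\pi r}\in A$ iff $v(r)=1$. So the set $\{n_s:s\in\pi h\}\in U$ is almost contained in $A$ or almost disjoint from it.

**Step 3.** Suppose $\dot U$ is not forced to be robust. Then there are an $\mathcal N^+$-system $T'$, a $T'$-name $\dot z$ and a $T$-name $\dot f$ such that $T'$ forces the following:

* $\dot z$ is $T$-generic;
* $\#\dot g'(l)\le\dot f[\dot z](l)$ for all $l$;
* $\dot U[\dot z]$ does not generate an ultrafilter.

By Lemma 4.3, some point of $T'$ lies over a node of $T$. Let $\pi:S\to T$ be its slow unfolding, and let $h$ be $S$-generic.

The ultrafilter $y_h$ agrees with the generic filter of $\pi h$ on statements about $\dot z$. So it decides each $\dot f[\dot z](l)$, and hence each $\dot g'(l)$. By (1), we obtain a $T'$-generic $g'$ with $V[g']=V[h]$ and $\dot z[g']=\pi h$. This contradicts Step 2. ∎

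An *atom over $T$ at $s$* is an ultrafilter $G_s*\dot U$, where $T$ is an $\mathcal N$-system and $\dot U$ names a robust ultrafilter on $T$ containing $\dot g$. Atoms exist by Proposition 5.1, after transport along $l\mapsto g(l)$. An atom at $s$ belongs to $\mathcal N$, converges to $s$, and is not thin.

**Lemma 5.2.** *Let $\pi:S\to T$ be a cover of $\mathcal N$-systems, and let $F$ be an atom over $T$ at $\pi r$. Exactly one ultrafilter on $S$ converges to $r$ and has image $F$. It is an atom.*

*Proof.* Write $F=G_{\pi r}*\dot U$. By Lemma 2.2, $U$ generates a robust ultrafilter in $V[h]$. Transporting it from $\pi h$ to $h$ gives an atom $F'$ at $r$ with $\pi(F')=F$.

For uniqueness, let $A\in F'$. At $r$, the set $\pi[A\cap h]$ contains a member of $U$. By the ccc, such a member is given by one of countably many $T$-names for members of $\dot U$. Let $\dot X$ name a member of $\dot U$ almost contained in all of them. By Lemma 2.2, we can remove a finite set from $\dot X$ so that some condition $O$ with stem $r$ forces $\dot X\subseteq\pi[A\cap\dot h]$.

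Let $A_0$ be the set of $u\in T$ such that "$u\in\dot X$" holds at $u$. Then $A_0\in F$ by (F3), and $O\cap\pi^{-1}[A_0]\subseteq A$. So every ultrafilter that converges to $r$ and has image $F$ contains $A$. ∎

## 6. Bases and lifting

From now on all ranks refer to $\mathcal N$. Let $W,W'\in\mathcal N$ with $\sigma(W)=\sigma'(W')$. An *amalgam* of $(W,\sigma)$ and $(W',\sigma')$ is a member of $\mathcal N$ on $\{(n,n'):\sigma(n)=\sigma'(n')\}$ with marginals $W$ and $W'$.

Call $(W,\sigma)$ *good* if it has an amalgam with every such $(W',\sigma')$. Call $W_0\in\mathcal N$ a *base* if every pair with image $W_0$ is good. A *base system* is a system whose steps are bases.

We need one observation about sums.

> (†) Let $\sigma(W)=\lim_{u\to X_0}E_u$, where a function $e$ has constant value $u$ mod $E_u$. Let $W=\lim_{t\to X}W_t$, where $e\circ\sigma$ has constant value $\bar e(t)$ mod $W_t$ and $\bar e$ is finite-to-one. Then $\sigma(W_t)=E_{\bar e(t)}$ for most $t$.

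Indeed, choose $A_u\in E_u$, inside $e^{-1}(u)$, belonging to none of the finitely many $\sigma(W_t)\ne E_u$ with $\bar e(t)=u$. Then use $\bigcup_uA_u\in\sigma(W)$.

**Lemma 6.1.**

(a) *Principal and selective ultrafilters are bases.*

(b) *Assume the hypotheses of (†), except that $\bar e$ need not be finite-to-one. Suppose $X,W_t\in\mathcal N$ and the $E_u$ are bases. If $(X,\bar e)$ is good, then so is $(W,\sigma)$.*

*Consequently, a sum of bases along a base is a base, and so is every front ultrafilter of a base system.*

*Proof.* (a) Over a principal ultrafilter, the Fubini product $W\otimes W'$ is an amalgam.

Let $\sigma(W)=U$ be selective. We claim that
$$W=\lim_{k\to Y}\lim_{i\to U}W_{k,i},$$
with all terms in $\mathcal N$ and $\sigma=i$ mod $W_{k,i}$. In rank $0$ this holds because $\sigma$ is injective mod $W$. Otherwise apply Lemma 3.1 to $\sigma$. In case (α), apply induction to $X$. In case (β), $\sigma(W_t)=U$ for most $t$, since a P-point is not in the closure of countably many other nonprincipal ultrafilters. So apply induction to the $W_t$.

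Given such representations of $W$ and $W'$, an amalgam is
$$\lim_{k\to Y}\lim_{k'\to Y'}\lim_{i\to U}W_{k,i}\otimes W'_{k',i}.$$

(b) Condition $X$ on $\bar e$ and regroup the limit. This replaces $X$ by an image, which is still good, and makes $\bar e$ finite-to-one. Given $(W',\sigma')$, condition it on $e\circ\sigma'$ to get $W'=\lim_{X'}W'_{t'}$. Let $X''$ be an amalgam of $X$ and $X'$.

By (†), for $X''$-most $(t,t')$, the ultrafilters $W_t$ and $W'_{t'}$ have the same image, and this image is a base. Amalgamate them and take the limit along $X''$. ∎

Fix a base system $Z$. A *move from $s\in Z$* is a pair $(W,\sigma)$ such that $W\in\mathcal N$, $\sigma$ maps into $Z$, and $\sigma(W)$ converges to $s$. It is *short* if $\sigma=s$ mod $W$ or $\sigma(W)=D_s$.

A *splitting* of the move is a representation $W=\lim_{t\to X}W_t$ in $\mathcal N$, together with a finite-to-one map $a$ into $Z$ such that $s\le a(t)\le\sigma$ mod $W_t$. Its *head* $(X,a)$ is a move from $s$. By the proof of Lemma 4.2, most of its *tails* $(W_t,\sigma)$ are moves from $a(t)$, and we discard the others. The splitting is *one-step* if the $a(t)$ are immediate successors of $s$.

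**Lemma 6.2.** *Let $(W,\sigma)$ be a move from $s$ of rank $\rho$. If $\rho=0$, it is short. Otherwise one of the following holds.*

* **(I)** *It has a splitting with head of rank $<\rho$, in which each tail either has $\sigma$ constant or has a one-step splitting with tails of rank $<\rho$.*
* **(II)** *We have $\operatorname{cf}\rho>\omega$ and $W=G_o*\dot U$, where $o$ is the root of an $\mathcal N_{<\rho}$-system $S$ and $\dot U$ names a robust ultrafilter. There is a strictly increasing finite-to-one map $\tau:S\to Z$ with $\tau o=s$, such that each $(D_v,\tau)$ is a move from $\tau v$. It is forced that $\sigma\ge\tau v$ mod $\dot U$ for every $v\in\dot h$.*

*Proof.* Let $\rho=0$ with $\sigma$ nonconstant. The node following $s$ below $\sigma$ is then an injective function mod $W$. This gives a one-step splitting with principal tails. A principal ultrafilter converges only to its own node, so the move is short.

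Define the *trunk* of an ultrafilter on $Z$ to be the chain of nodes whose cones it contains.

Suppose $W=\lim_XW_t$ with all terms of rank $<\rho$. The trunk $z_t$ of $\sigma(W_t)$ is finite for most $t$. Otherwise, delete the cones above the nodes $z_t(\operatorname{ht}(s)+1+\#t)$ from the cone above $s$. This leaves a condition with stem $s$ that is not in $\sigma(W)$.

Let $a(t)$ be the top of $z_t$. Modulo $W_t$, either $\sigma=a(t)$, or the node $\sigma^+$ following $a(t)$ below $\sigma$ is nonconstant. Condition $X$ on $a$ and regroup the limit. This gives a splitting with head of rank $<\rho$. Each tail either has $\sigma$ constant, or is a limit as in (β) for $\sigma^+$. The last sentence of Lemma 3.2 now gives (I).

Suppose instead that $W=G_{o'}*\dot U$, where $o'$ is the root of an $\mathcal N_{<\rho}$-system. We may assume this system decides whether the trunk $\dot z$ of $\sigma(\dot U)$ is finite.

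If it is finite, take a front that decides its top $a(u)$, and also decides whether $\sigma=a(u)$ mod $\dot U$. Where this equality fails, Lemma 3.1 writes $G_u*\dot U$ as a limit as in (β) for $\sigma^+$. We obtain (I) as before.

If $\dot z$ is infinite, then $G_{o'}$ lies over $s$. Its fast unfolding gives (II), by Lemma 4.1 and (1). ∎

In case (II), let $\dot p$ name a map into $\dot h$ that is nonconstant and satisfies $\tau\circ p\le\sigma$, both mod $\dot U$. Lemma 2.1 gives a splitting whose head $(X,\tau)$ is an atom over $S$ and whose tails have rank $<\rho$. We call it the *$p$-splitting*. One such $p$ sends $n$ to the last $v\in h$ with $\tau v\le\sigma(n)$.

**Proposition 6.3 (lifting).** *Let $\pi:P\to Z$ be a cover by an $\mathcal N$-system, and let $(W,\sigma)$ be a move from $\pi r$. There is a member of $\mathcal N$ on $\{(n,r'):\sigma(n)=\pi r'\}$ whose first marginal is $W$ and whose second marginal converges to $r$.*

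*Proof.* Short moves lift: if $\sigma(W)=D_{\pi r}$, amalgamate $W$ with $D_r$. If the head and tails of a splitting lift from every starting node, then so does the move, by taking the limit of the lifts. Induction on rank therefore handles rank $0$ and case (I).

In case (II), it remains to lift $(X,\tau)$, where $X$ is an atom over $S$ at $o$. Build a system $\tilde S$ of pairs $(v,r')$ with $\tau v=\pi r'$, starting from $(o,r)$. As the step at $(v,r')$, use a lift of $(D_v,\tau)$ from $r'$, which exists by induction.

The first projection $\tilde S\to S$ is a cover. By Lemma 5.2, $X$ is the image of an atom over $\tilde S$ at its root. The preimage in $\tilde S$ of any condition of $P$ with stem $r$ is a condition with stem $(o,r)$. So this atom is the required lift. ∎

## 7. The amalgamation theorem

**Theorem 7.1.** *Every atom over a base system $Z$ is a base.*

*Proof.* We show, by induction on the rank $\rho$ of $W$, that $(W,\sigma)$ is good whenever $\sigma(W)$ is an atom over $Z$. Write $\sigma(W)=F_s$, where $F_u=G_u*\dot U_0$ for $u\in Z$. Then $(W,\sigma)$ is a move from $s$. It is not short, so $\rho>0$.

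Call a splitting $W=\lim_XW_t$ *early* if $\sigma(W_t)=F_{a(t)}$ for most $t$, and *late* otherwise. By (†), one-step splittings are early.

**Claim 1.** *If an early splitting has good tails, then $(W,\sigma)$ is good.*

Let $\sigma'(W')=F_s$. Repeatedly condition $W'$ on the next node below $\sigma'$. This gives a cover $\pi:P\to Z$ by an $\mathcal N$-system, and a continuous family $(W'_r)_{r\in P}$ in $\mathcal N$, with $W'$ at the root and $\sigma'(W'_r)=F_{\pi r}$.

By Proposition 6.3, lift the head $(X,a)$ from the root of $P$ to an ultrafilter $\tilde X$. For $\tilde X$-most $(t,r)$, amalgamate $W_t$ with $W'_r$. The limit along $\tilde X$ has first marginal $W$. By continuity its second marginal is $W'$. This proves Claim 1.

**Claim 2.** *In a late splitting, most $\sigma(W_t)$ are thin. Moreover, there are nodes $s\le\bar e(t)\le a(t)$ such that $\bar e(X)$ is an atom over $Z$ at $s$, and $(W,\sigma)$ is good if $(X,\bar e)$ is.*

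Since $a$ is finite-to-one, we can choose $A_u\in F_u$ with $A_{a(t)}\notin\sigma(W_t)$ for most $t$. For $n\ge s$, let $e(n)$ be the greatest $u$ with $s\le u\le n$ such that $n\in A_{u'}$ whenever $s\le u'<u$. Then $e\circ\sigma\le a(t)$ mod $W_t$. So $e\circ\sigma$ has a constant value $\bar e(t)$ mod $W_t$.

By (F1), it holds at $s$ that $A_u\in\dot U_0$ for all $u\ge s$ on the generic branch. Hence $e$ is nonconstant mod $\dot U_0$ at $s$, and $\bar e(X)=e(F_s)$ is an atom. Lemma 2.1 gives
$$F_s=\lim_{u\to e(F_s)}E_u,\qquad E_u=G_u*\dot n_u,\qquad e=u\text{ mod }E_u,$$
where $\dot n_u$ names a node of the generic branch above $u$.

Thus $E_u$ is the image of a front ultrafilter under a map $f$ with $u\le f(v)\le v$. By induction on the rank of the front, such an image is itself a front ultrafilter. So $E_u$ is a thin base, and Lemma 6.1(b) gives the assertion about goodness.

Finally, choose thin sets $C_u\in E_u$ inside $e^{-1}(u)$. Since $\bigcup_uC_u\in F_s$, most $\sigma(W_t)$ contain $C_{\bar e(t)}$. This proves Claim 2.

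By the claims and induction, it suffices to find an early splitting with tails of rank $<\rho$, or a late splitting with head of rank $<\rho$. We apply Lemma 6.2.

**Case (I).** If the given splitting is late, we are done. If it is early, its tails have nonconstant $\sigma$. They therefore have one-step splittings with tails of rank $<\rho$. Apply Claim 1 twice.

**Case (II).** Let $\Theta=\{v\in S:\tau(D_v)\text{ is not thin}\}$.

*Suppose that $\dot h\cap\Theta$ is infinite at $o$.* Let $p(n)$ be the last $v\in h\cap\Theta$ whose successor $v^+$ on $h$ satisfies $\tau v^+\le\sigma(n)$.

If the $p$-splitting were late, Claim 2 would give downward closed thin sets $C_v\in\sigma(W_v)$. By Lemma 2.1, at $o$ we would have $\sigma(n)\in C_{p(n)}$ for $U$-most $n$. Then $\tau v^+\in C_v$ for infinitely many $v\in h\cap\Theta$. This contradicts (F3), since $C_v\notin\tau(D_v)$ for $v\in\Theta$. So the splitting is early, and we are done.

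*Suppose that $\dot h\cap\Theta$ is finite at $o$.* There is a front each of whose nodes $v$ is the stem of a condition disjoint from $\Theta$. It gives a splitting with head of rank $<\rho$ and tails $G_v*\dot U$. If this splitting is late, we are done. If it is early, it suffices to treat its tails, which again have the form (II).

So we may assume $\Theta=\emptyset$. After pruning $S$, the map $\tau$ sends the immediate successors of each $v$ into a downward closed thin set $C_v$.

Put $\dot z=\tau\dot h$. The point $G_o$ lies over $s$. Let $\pi:P\to Z$ be its slow unfolding, an $\mathcal N_{<\rho}$-system, and let $h'$ be $P$-generic.

We check by induction on $l$ that $y_{h'}$ decides $\dot h(l)$. Suppose it decides $\dot h(l)=v$. Choose $b\in\pi h'\setminus C_v$. Then $y_{h'}$ says that $b\in\dot z$, and hence that $\tau(\dot h(l+1))\le b$. This leaves finitely many values for $\dot h(l+1)$, so $y_{h'}$ decides it.

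By (1), we may therefore replace $(S,\tau)$ in (II) by the cover $(P,\pi)$. Take a $p$-splitting. Its head $X$ is an atom over $P$ at the root. If the splitting is early, we are done. If it is late, we must show that $(X,\bar e)$ is good.

Let $q(r)\le r$ be the node over $\bar e(r)$. Then $q(X)$ converges to the root and projects to the atom $\bar e(X)$. By Lemma 5.2, it is the only ultrafilter with these two properties, and it is not thin. It follows that $q$ is nonconstant, at the root, modulo the name defining $X$: otherwise $q(X)$ would contain the downward closure of a front. Lemma 2.1 now gives
$$X=\lim_{r\to q(X)}Y_r,\qquad Y_r\in\mathcal N,\qquad q=r\text{ mod }Y_r.$$

Let $\sigma'(W')=\bar e(X)$. By Proposition 6.3, lift $(W',\sigma')$ from the root of $P$ to an ultrafilter $\tilde W$ on pairs $(n,r)$. By uniqueness, its second marginal is $q(X)$. Hence $\lim_{(n,r)\to\tilde W}Y_r\times\{n\}$ is an amalgam of $X$ and $W'$. ∎

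**Corollary 7.2.** *Every $W\in\mathcal N$ is a finite-to-one image of a base. Hence every $\mathcal N$-system has a cover by a base system, mapping root to root.*

*Proof.* The second assertion follows by applying the first to each step, level by level.

For the first, induct on the rank $\rho$. Rank $0$ is Lemma 6.1(a). If $\rho>0$, then $W=\lim_XW_t$ with each $W_t$ nonprincipal of rank $<\rho$. Here $X$ either has rank $<\rho$, or is an atom over an $\mathcal N_{<\rho}$-system (Lemma 3.1, with $a$ the identity).

In both cases $X$ is a finite-to-one image $q(\tilde X)$ of a base. In the second case, cover the system by induction and use Lemma 5.2 and Theorem 7.1.

Write $W_t=f_t(\tilde W_t)$, with $\tilde W_t$ a base and $f_t$ finite-to-one. The sum of the $\tilde W_{q(x)}$ along $\tilde X$ is a base, and $(x,m)\mapsto f_{q(x)}(m)$ maps it to $W$. This map is finite-to-one on the set where $\#f_{q(x)}(m)\ge\#x$, which belongs to the sum. ∎

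## 8. The model

Let $H$ be $\operatorname{Col}(\omega,\omega_2^L)$-generic over $L$. In $L[H]$, let $\mathbb Q$ be the set of branches that are generic over $L$ for some $\mathcal N$-system of $L$, with nodes coded by integers. Every such system has generic branches in $L[H]$. Put $g'\le g$ if $g\in L[g']$.

Force with $\mathbb Q$ over $L[H]$. Let $\mathbb R^*$ be the union of the reals of $L[g]$, for $g$ in the generic filter, and let
$$M=L(\mathbb R^*).$$
For a real $p\in L[g]$, write $g\Vdash^*\varphi(p)$ if $g$ forces $M\models\varphi(p)$. We allow ordinals and $\mathbb R^*$ as further parameters. Every element of $M$ is definable in $M$ from such parameters and one member of $\mathbb R^*$.

By the factor lemma for the collapse [Je, Ch. 26], $L[H]$ is a $\operatorname{Col}(\omega,\omega_2^L)$-extension of each $L[g]$. By homogeneity, truth in $L[H]$ about elements of $L[g]$ is uniformly definable in $L[g]$. In particular, so is $g\Vdash^*\varphi(p)$. This gives:

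> (R) A property of $g$ that is true in $L[H]$ is forced by some condition through which $g$ passes. That condition is an $\mathcal N$-system, and all its generic branches in $L[H]$ have the property.

Branches generic for base systems are dense in $\mathbb Q$. Otherwise, by (R), some system would have no generic branch with such an extension, contrary to Corollary 7.2.

**Proposition 8.1.** *If $z$ is generic for a base system $Z$ and $p\in L[z]$ is a real, then $z$ decides every $\varphi(p)$.*

*Proof.* Write $p=\dot p[z]$, and suppose two extensions of $z$ disagree. By (R), they are generic for systems $T_1,T_2$ that carry names $\dot z_1,\dot z_2$ for $Z$-generic branches, with the following properties. Both names evaluate to $z$ on the given extensions. Every $T_1$-generic forces $\varphi(\dot p[\dot z_1])$, and every $T_2$-generic forces $\neg\varphi(\dot p[\dot z_2])$.

By Lemma 4.3, some node of $z$ has both a point of $T_1$ and a point of $T_2$ over it. Starting from this pair, we build an $\mathcal N$-system $S$. Each node $v$ will carry points $y_v^1,y_v^2$ of $T_1,T_2$ over a common node $s_v\in Z$.

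Suppose $v$ has even height $l$. By Lemma 4.2, write $y_v^1=\lim_{t\to X}y_t^1$, where $y_t^1$ lies over $a(t)>s_v$ and decides $\dot g_1(l)$. Let $(y_r^2)_{r\in P}$ be the slow unfolding of $y_v^2$. By Proposition 6.3, lift the move $(X,a)$ from the root of $P$. Use the lift as the step at $v$, and let the successor $(t,r)$ carry $(y_t^1,y_r^2)$. At odd heights, exchange the roles of $1$ and $2$.

Both families of points are continuous. Let $h\in L[H]$ be $S$-generic. By Lemma 4.1, $L[h]$ contains generic branches $g_1,g_2$ of $T_1,T_2$. Both $\dot z_1[g_1]$ and $\dot z_2[g_2]$ contain $s_v$ for almost all $v\in h$, so they are equal. Thus $h\in\mathbb Q$ forces both a statement and its negation, a contradiction. ∎

Every real of $M$ therefore has the form $\{n:z\Vdash^*\varphi(n,p)\}$ for some $z$ in the generic filter, and so lies in $L[z]$. Hence $\mathbb R^M=\mathbb R^*$. Each $L[z]$ is a ccc extension of $L$, so $\omega_1^M=\omega_1^L$.

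**Proposition 8.2.** *$M$ satisfies DC.*

*Proof.* Since $M\models V=L(\mathbb R)$, it suffices to treat relations on the reals. Suppose some condition forces that $\varphi(\cdot,\cdot,p)$ defines a relation in which every real has a successor, but which has no infinite chain.

A *state* is a triple $(T,\dot p,\dot x)$, where $T$ is an $\mathcal N$-system all of whose generic branches force this about $\dot p$, and $\dot x$ names a real. States exist by (R).

An *extension* of this state is a state $(T',\dot p',\dot x')$ together with a $T'$-name $\dot z$ for a $T$-generic branch. We require that $\dot p'=\dot p[\dot z]$, and that every $T'$-generic forces $\varphi(\dot x[\dot z],\dot x',\dot p')$. The name $\dot z$ induces a complete homomorphism $B_T\to B_{T'}$. Under it, a point over $s$ pulls back to $G_s$.

Let $I\subseteq T$ be the set of nodes over which lies a point of some extension. Every $T$-generic $g\in L[H]$ can be strengthened in $\mathbb Q$ to decide a successor of $\dot x[g]$. By (R) and Lemma 4.3, $g$ is almost contained in $I$. So $I$ belongs to every atom over $T$.

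In $L$, build an $\mathcal N$-system $S$ whose nodes $v$ carry a state $(T_v,\dot p_v,\dot x_v)$ and a point $y_v$ of $T_v$. Given $y_v=\lim_{u\to Y}G_u$, choose atoms $F_u$ over $T_v$ at $u$, and let the step at $v$ be $D_v=\lim_{u\to Y}F_u$. It contains the set $I$ of this state. The successor indexed by $s\in I$ carries an extension and a point over $s$.

We have $y_v=\lim_{s\to D_v}G_s$. Moreover, every maximal antichain of $B_{T_v}$ is met by $G_s$ for $D_v$-most $s$, because this is true for almost all $s$ on any generic branch.

Let $h$ be $S$-generic and $v\in h$. The pullbacks to $B_{T_v}$ of the points $y_w$, for $w\ge v$, form a continuous family. By the preceding paragraph, (F3) and Lemma 4.1, its limit along $h$ meets every maximal antichain. It therefore gives a $T_v$-generic branch $g_v$.

These generics cohere under the homomorphisms, and $\langle g_v:v\in h\rangle\in L[h]$. So $h$ forces that $\langle\dot x_v[g_v]:v\in h\rangle$ is an infinite chain. But $h$ extends the first $g_v$, which forces that there is none. ∎

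**Proposition 8.3.** *In $M$, every subset of $[\omega]^\omega$ is Ramsey.*

*Proof.* Consider the set defined by $\varphi(\cdot,p)$. Let $g$ be generic for a base system $T$, with $p\in L[g]$. By density, it suffices to find an extension of $g$ forcing that this set is Ramsey.

Let $\dot U$ name a robust ultrafilter on $T$ containing $\dot g$, and put $F_s=G_s*\dot U$. Let $Z$ be the tree of finite strictly increasing sequences of nodes of $T$ that begin at the root. Give it the step $F_s$ at each sequence ending in $s$. By Theorem 7.1, $Z$ is a base system.

Identify $U=\dot U[g]$ with a selective ultrafilter on $\omega$ in $L[g]$, via $l\mapsto g(l)$. Let $x\in L[H]$ be any infinite pseudo-intersection of $U$ with $0\notin x$. The root followed by the nodes $g(l)$, $l\in x$, determines a branch $g_x$ of $Z$, and $L[g_x]=L[g][x]$.

We check with (F3) that $g_x$ is generic. Only finitely many nodes of $Z$ end in a given $s$, so it suffices to consider families $A_s\in F_s$ $(s\in T)$ in $L$. For almost all $s\in g$ we have $A_s\in\dot U[g]$. By selectivity, some $X\in U$ satisfies $g(l')\in A_{g(l)}$ for all $l<l'$ in $X$. Since $x\subseteq^*X$, the criterion holds.

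By Proposition 8.1, $g_x$ decides $\varphi(x,p)$. Its decision is expressed by a fixed formula $\psi(x)$ in $L[g][x]$, with parameters in $L[g]$.

We now use two theorems of Mathias [Ma] about Mathias forcing relative to a selective ultrafilter $U\in L[g]$. Every infinite pseudo-intersection of $U$ is generic over $L[g]$. Every statement is decided by a condition $(\emptyset,X)$ with $X\in U$.

Choose such an $X$ deciding $\psi$, and in $L[H]$ choose an infinite pseudo-intersection $x\subseteq X\setminus\{0\}$ of $U$. Suppose $g'\le g_x$ and $x'\in L[g']$ is an infinite subset of $x$. Then $g'\le g_{x'}$, and $g_{x'}$ decides $\varphi(x',p)$ in the direction fixed by $X$. So $g_x$ forces that $x$ is homogeneous. ∎

This completes the proof of Theorem A.

*Proof of the Corollary.* Above its stem, any Laver tree is isomorphic to the tree of finite increasing sequences. Under this isomorphism, each $[x]^\omega$ corresponds to the branches of a Laver subtree. So all sets in $M$ are Laver measurable.

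Now force over $M$ with $\operatorname{Col}(\omega_1,\mathbb R)$. By DC this adds no reals, and the extension satisfies ZFC. By homogeneity, every set of reals definable there from reals and ordinals belongs to $M$. ∎

## 9. Baire's grand theorem needs an inaccessible

*Proof of Theorem B.* Work in ZF + DC, and suppose $\omega_1$ is not inaccessible in $L$. Then $\omega_1=\omega_1^{L[c]}$ for some real $c$. So there is a set $X$ of nonempty well-founded trees on $\omega$ with exactly one tree of each countable rank. We regard $X$ as a subset of the compact space $P=2^{\omega^{<\omega}}$.

Let $E=(\omega\cup\{*\})^\omega$, with discrete factors, and let $\bar*$ be the constant sequence. For $w\in X$, the set $C_w=\{s^\frown\bar*:s\in w\}$ is countable, closed in $E$, and disjoint from $\omega^\omega$. In $P\times E^\omega$, put
$$A=\bigcup_{w\in X}\{w\}\times C_w^{\,\omega},\qquad B=\{(w,y):\exists k\ y_k\in\omega^\omega\}.$$
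These sets are disjoint, and $B$ is $F_\sigma$. We show that the indicator function of $A$ on $A\cup B$ violates GBT.

*It is not of Baire class 1.* Otherwise $A\subseteq\bigcup_jK_j$, where each $K_j$ is closed and disjoint from $B$. By the Baire category theorem in $C_w^{\,\omega}$, each $w\in X$ has indices $j,k$ and elements $y_0,\dots,y_{k-1}\in C_w$ such that
$$(w,y_0,\dots,y_{k-1},y,\bar*,\bar*,\dots)\in K_j\quad\text{for all }y\in C_w.$$
There are only countably many possible data, so uncountably many $w$ share the same data.

The union of these trees is ill-founded, because their ranks are unbounded. Let $z$ be a branch of it, and among these trees choose $w_i$ containing $z{\restriction}i$. A subsequence of $(w_i)$ converges to some $w\in P$. Since $K_j$ is closed,
$$(w,y_0,\dots,y_{k-1},z,\bar*,\bar*,\dots)\in K_j\cap B,$$
a contradiction.

*Its restriction to each nonempty compact $K\subseteq A\cup B$ has a point of continuity.* This is clear unless $K\cap A$ is dense in $K$. In that case $K\cap A=K\setminus B$ is a dense $G_\delta$ subset of $K$. Its projection to $P$ is an analytic subset of $X$, and so is countable by the boundedness theorem.

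By the Baire category theorem, one of the closed sets $\{w\}\times C_w^{\,\omega}$ contains a nonempty relatively open subset of $K$. The function is constant there.

Thus GBT fails. The converse consistency implication is Notaro's theorem that GBT holds in Solovay's model [No]. ∎
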